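\documentclass[oneside,12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\q}{\mathfrak{q}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{conj}[lem]{Conjecture}

\title{On the purity conjecture for torsors\\ over regular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a regular integral scheme and let $G$ be a reductive group over $X$. We prove that a $G$-torsor over the
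function field of $X$ which is unramified in codimension one extends, Zariski-locally, to a blow-up of $X$ whose
centre consists of ramified points of mixed characteristic. In particular, such a torsor has good reduction at every
valuation with a centre on $X$. This establishes the purity conjecture of Colliot-Th\'el\`ene and Sansuc up to a
blow-up, in all dimensions and all characteristics. Resolution of singularities is not used.
\end{abstract}

\section{Introduction}

Let $X$ be a regular integral Noetherian scheme with function field $K$, and let $G$ be a reductive group over $X$ in
the sense of~\cite{SGA3}. A $G$-torsor over $K$ is \emph{unramified} on $X$ if it extends to the local ring of every
point of codimension one. The following statement goes back to a question of J.-L.~Colliot-Th\'el\`ene and
J.-J.~Sansuc~\cite[Question 6.4]{CTS}.

\begin{conj}\label{conj}(Purity conjecture)
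If $R$ is a regular local ring, then every $G$-torsor over $\Frac(R)$ which is unramified on $\Spec(R)$ extends to $R$.
\end{conj}

The conjecture was proved in~\cite{CTS} for tori, and for all $G$ if $\dim R\le 2$. Several other groups were treated
over rings containing a field of characteristic zero~\cite{ChP,Pa}. Related results are purity for the Brauer
group~\cite{C-Br} and the recent theorems on isotropy of quadratic forms~\cite{PaGT,Tu}. One can only expect local
extensions, since the global statement is false~\cite{AW}.

Purity is closely tied to the Bass--Quillen and Grothendieck--Serre conjectures, see~\cite{C-Prob}. Recall that a
regular local ring $(R,\m)$ is \emph{ramified} if it has mixed characteristic $(0,p)$ and $p\in\m^2$. For unramified
rings, the Grothendieck--Serre conjecture and the Bass--Quillen conjecture for torsors were completed by
F.~Liu~\cite{Liu}. For ramified rings there are results in small dimension, due to A.~Stavrova~\cite{St},
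N.~Guo~\cite{Guo-2} and Y.~Li~\cite{Li}. In arbitrary dimension, both conjectures are also known after passing to
valuation rings~\cite{Guo-val,GuLi}, and hence locally on a blow-up. We establish the corresponding form of the
purity conjecture, with control of the centre.

\begin{thm}\label{thm:main}
Let $X$ be a regular integral Noetherian scheme with function field $K$. Let $G$ be a reductive group over $X$, and let
$E$ be a $G$-torsor over $K$ which is unramified on $X$. Then there are a closed subset $Z\subset X$ and a blow-up
$X'\to X$ with centre supported on $Z$, such that
\begin{enumerate}
\item the local ring of $X$ at every point of $Z$ is ramified and has dimension $\ge 3$;
\item $E$ extends to every local ring of $X'$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
In the setting of Theorem~\ref{thm:main}, the torsor $E$ extends to every valuation ring of $K$ with a centre on $X$.
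Moreover, Conjecture~\ref{conj} holds for all unramified regular local rings.
\end{cor}

We do not prove that $Z$ can be taken empty, so Conjecture~\ref{conj} for ramified rings is not settled here.

The main point is the assertion on valuation rings (Theorem~\ref{thm:val}). For a divisorial valuation it can be
reduced to dimension two. A general valuation may have defect, and no local uniformization is available for it. In
the ramified case there is also no smooth fibration along which to move it. We show that every real valuation centred
on a regular local ring is joined to the order valuation by finitely many \emph{twisted discs}
(Theorem~\ref{thm:disc}). These are Banach rings which agree with a Tate algebra in one variable up to a small error,
but need not contain its field of constants. They behave like regular rings of dimension two, so good reduction passes
from the boundary of a twisted disc to all of its points.

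The construction uses the key polynomials of S.~MacLane and M.~Vaqui\'e~\cite{ML,Va}, in a truncated setting similar
to that of close local fields~\cite{De}. Variables are removed one at a time, as in~\cite{Te-ins}. Twisted discs play
the part of the completed ring $\widehat{A(x)}$ and its product decomposition in~\cite{St}. The theorem of
Liu is used beyond the case of discrete valuation rings only to locate the centre of the blow-up.

\section{Preliminaries}

We write $H^1(S,G)$ for the set of isomorphism classes of $G$-torsors over a ring $S$. We need three known results.

\begin{thm}\label{thm:known}
Let $G$ be a reductive group over a regular local ring $R$.
\begin{enumerate}
\item[(a)] \cite{Liu} If $R$ is flat and geometrically regular over a field or a Dedekind ring, then
$H^1(R,G)\to H^1(\Frac(R),G)$ is injective. For discrete valuation rings this is due to~\cite{Ni,Guo-ded}.
\item[(b)] \cite[Th\'eor\`eme 6.13]{CTS} Conjecture~\ref{conj} holds if $\dim R\le 2$.
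\item[(c)] \cite[Theorem 3.5]{CF} If $R$ is a field, then the fibres of a $G$-torsor over $\mathbb{P}^1_R$ at any two
rational points are isomorphic.
\end{enumerate}
\end{thm}

A reductive group $G$ over a regular local ring $R$ admits a closed embedding into some
$GL_N$~\cite[Corollary 3.2]{Th}, and $Y=GL_N/G$ is an affine $R$-scheme~\cite[Theorem 9.4.1]{Al}. If an $R$-algebra
$S$ is local or is a principal ideal domain, then
\begin{equation}\label{eq:orbits}
H^1(S,G)=GL_N(S)\backslash Y(S).
\end{equation}

\begin{lem}\label{lem:glue}
Let $R$ and $G$ be as above. All rings below are $R$-algebras.
\begin{enumerate}
\item[(a)] Let $S$ be a normal Noetherian domain. Suppose that a torsor over a dense open $U_0\subset\Spec(S)$ has
generic fibre extending to all local rings of dimension one. Then it extends to an open $U\supset U_0$ containing all
points of codimension one.
\item[(b)] Let $S$ be a local ring with residue field $F$, and let $S'\subset S$ be the preimage of a valuation ring
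$V$ of $F$. Torsors over $S$ and over $V$ which are isomorphic over $F$ come from one torsor over $S'$.
\item[(c)] Let $V$ be a valuation ring of rank one with fraction field $F$, and let $\widehat V$, $\widehat F$ be the
completions. Torsors over $F$ and over $\widehat V$ which are isomorphic over $\widehat F$ come from one torsor over $V$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Only finitely many points $x$ of codimension one lie outside $U_0$. Spread out an extension at $x$ to a
neighbourhood $U_1$. The generic isomorphism is defined on $U_0\cap U_1$ outside a proper closed subset, whose closure
does not contain $x$. Remove this closure from $U_1$, glue, and repeat.

(b) Use~\eqref{eq:orbits}, the equality $Y(S')=Y(S)\times_{Y(F)}Y(V)$, and the surjectivity of $GL_N(S)\to GL_N(F)$.

(c) Use~\eqref{eq:orbits}, $GL_N(\widehat F)=GL_N(\widehat V)GL_N(F)$, and $Y(V)=Y(F)\cap Y(\widehat V)$.
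\end{proof}

A \emph{valued ring} is a domain $T$ with a valuation $w\colon T\to\mathbb{R}\cup\{\infty\}$ which is finite on non-zero
elements. We set
$$
T_{\ge\gamma}=\{t\mid w(t)\ge\gamma\},\qquad T^\circ=T_{\ge 0},\qquad
\gr T=\bigoplus_{\gamma\in\mathbb{R}}T_{\ge\gamma}/T_{>\gamma},
$$
and denote by $\ini(t)\in\gr T$ the initial form of $t\neq 0$. A \emph{morphism} of valued rings is a ring
homomorphism which does not decrease values. For $\kappa>0$ consider the graded ring
$$
T^{[\kappa]}=\bigoplus_{\gamma\in\mathbb{R}}T_{\ge\gamma}/T_{\ge\gamma+\kappa}.
$$
It comes with transition maps from degree $\gamma'$ to degree $\gamma$ for all $\gamma'\ge\gamma$.

A \emph{$\kappa$-approximation} of $T$ by a valued ring $(P,\mu)$ is an isomorphism of graded rings
$T^{[\kappa]}\cong P^{[\kappa]}$ commuting with the transition maps. It induces $\kappa'$-approximations for
$\kappa'\le\kappa$, and an isomorphism $\gr T\cong\gr P$. The rings $T$ and $P$ may have different characteristics.
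We say that $t\in T_{\ge\gamma}$ \emph{lifts $f\in P_{\ge\gamma}$ at level $\gamma$} if their classes in degree
$\gamma$ correspond. Then $t$ lifts $f$ at all lower levels as well. By a \emph{lift} $\tilde f$ of $f\ne0$, with no level
specified, we mean a lift at level $\mu(f)$. It satisfies $w(\tilde f)=\mu(f)$. We also put $\tilde 0=0$.

\begin{lem}\label{lem:filt}
Let $A$ be a ring with an exhaustive decreasing ring filtration $(A_\gamma)_{\gamma\in\mathbb{R}}$, and let $(P,\mu)$ be a
valued ring. Suppose given additive surjections $\pi_\gamma\colon A_\gamma\to P_{\ge\gamma}/P_{\ge\gamma+\kappa}$ with
kernels $A_{\gamma+\kappa}$, compatible with products and transition maps. Then the separated completion of $A$ is a
valued ring, and the $\pi_\gamma$ define a $\kappa$-approximation of it by $P$.
\end{lem}
\begin{proof}
Let $a\notin\bigcap A_\gamma$, and choose $\gamma$ with $a\in A_\gamma\setminus A_{\gamma+\kappa}$. Let $f$ represent
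$\pi_\gamma(a)$, and let $\beta=\mu(f)\in[\gamma,\gamma+\kappa)$. An element of $A_\beta$ with image $f$ is congruent to
$a$ modulo $A_{\gamma+\kappa}$, so $a\in A_\beta$. Also $a\notin A_{\beta'}$ for $\beta'>\beta$. Set $w(a)=\beta$.
As $\pi_\beta(a)$ is represented by an element of value exactly $\beta$ and $\mu$ is multiplicative, so is $w$.
\end{proof}

Let $T$ be $\kappa$-approximated by $P$, and let $\Sigma\subset P\setminus\{0\}$ be multiplicative. Denote by $T_\Sigma$ the
completion of the localization of $T$ at all lifts of elements of $\Sigma$. The ring $(\Sigma^{-1}P)^{[\kappa]}$ is the
localization of $P^{[\kappa]}$ at the classes of the $s\in\Sigma$ in degrees $\mu(s)$, and similarly for $T$. Hence
$T_\Sigma$ is $\kappa$-approximated by $\Sigma^{-1}P$. A morphism from $T$ to a complete valued field extends to $T_\Sigma$
if it preserves the values of lifts of elements of $\Sigma$.

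\section{Twisted polydiscs}

A \emph{twisted polydisc of dimension $n$} is a complete valued ring which, for some $\kappa>0$, is $\kappa$-approximated by
$L[x_1,\ldots,x_n]$ with the Gauss valuation. Here $L$ is a non-trivially valued field, which we may assume complete.
If $n=1$, we speak of a \emph{twisted disc}. By completeness, lifts of elements of $L^\times$ are units. In particular,
a twisted polydisc of dimension $0$ is a field.

The next lemma is analogous to the extension theorem for vector bundles on the punctured spectrum of
$\mathbf{A}_{\inf}$~\cite{Ke}.

\begin{lem}\label{lem:hartogs}
Let $D$ be a twisted disc and $F=\Frac(D)$. Then $D$ is a principal ideal domain, $D^\circ/D_{>0}\cong l[x]$ for a
field $l$, and
$$
GL_N(F)=GL_N(F^\circ)\cdot GL_N(D)\quad\mbox{for all }N\ge1.
$$
\end{lem}
\begin{proof}
The second claim is clear, $l$ being the residue field of $L$. We denote reduction by a bar. Every non-zero $a\in D$ is a
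unit multiple of an element $a_0$ of value $0$. Set $\deg a=\deg\bar a_0$.

We show that $D$ is Euclidean for this degree. Let $q\ne 0$. We can assume that $w(q)=0$ and $\bar q$ is monic. Let
$q_0\in L^\circ[x]$ be monic with reduction $\bar q$. After decreasing $\kappa$, the element $q$ is a lift of $q_0$.
Let $a\in D$ have value $\gamma$, and let it lift $f=q_0u+r$, where $\deg r<\deg q_0$ and $\mu(u),\mu(r)\ge\gamma$. Then
$a-q\tilde u$ lifts $r$ at level $\gamma$. If $\mu(r)<\gamma+\kappa$, this element is non-zero of degree $<\deg q$.
Otherwise it has value $\ge\gamma+\kappa$, and we repeat. If the process does not stop, then $a\in qD$ by completeness.

Let $g\in GL_N(F)$, $\Lambda=g^{-1}(F^\circ)^N$ and $M=D^N\cap\Lambda$. Every element of $\Lambda$ is moved into $M$ by
an element of $D$ of value $0$. So the image $\bar M$ of $M$ in $\Lambda/F_{>0}\Lambda\cong l(x)^N$ is an $l[x]$-submodule
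spanning this space. The same holds for the duals of $D^N$ and $\Lambda$, and the resulting module pairs with $\bar M$
into $l[x]$. Hence $\bar M$ is finitely generated, and so free of rank $N$. Lift a basis to $m_1,\ldots,m_N\in M$. This
is a basis of $\Lambda$, and it remains to see that it is a basis of $D^N$.

If not, Euclidean division gives $m\in D^N$ with $qm=\sum a_im_i$, where the $a_i$ are not all zero and the non-zero
ones have degree $<\deg q$. Multiplying $q$ and $m$ by units, we get $w(q)=0=\min w(a_i)$. Then $m\in M$, but
$\bar m=\sum(\bar a_i/\bar q)\bar m_i$ is not in $\bigoplus l[x]\bar m_i$. This is a contradiction.
\end{proof}

The rest of this section is devoted to the following result.

\begin{thm}\label{thm:disc}
Let $T$ be a twisted polydisc of dimension $n\ge 1$, and let $T\to F$ be a morphism to a complete valued field $(F,v)$.
Then there are a twisted polydisc $T'$ of dimension $n-1$, a twisted disc $D$, and morphisms
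$$
T\to T'\to F,\qquad T\to D\to\widehat{\Frac(T')}.
$$
The first composite is the given morphism, the second is induced by $T\to T'$, and $T\to D$ preserves values.
\end{thm}

Write $P=L[x_1,\ldots,x_n]$ and $x=x_1$. A valuation on $L[x]$ is extended to $P$ by taking the minimum over the
coefficients of the monomials in $x_2,\ldots,x_n$. A monic $\varphi\in L[x]$ of degree $e\ge1$ is \emph{orthogonal}
for $\mu$ if
$$
\mu\Bigl(\sum a_i\varphi^i\Bigr)=\min_i\mu(a_i\varphi^i)\quad\mbox{whenever }\deg_x a_i<e.
$$
If this holds in $L[x]$, it holds in $P$. The following lemma transports a change of valuation from $P$ to $T$. The loss
of precision depends only on polynomials of degree $<e$.

\begin{lem}\label{lem:aug}
Let $\mu\le\mu'$ be valuations on $L[x]$ extending that of $L$, and let $\varphi$ of degree $e$ be orthogonal for both.
Assume that $\mu'\le\mu+\delta$ in degrees $<e$, and that $\kappa'=\kappa-2\delta>0$. Let $T$ be $\kappa$-approximated by
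$(P,\mu)$, and let $T\to F$ be a morphism to a complete valued field such that
\begin{equation}\label{eq:point}
v(\tilde g)\ge\mu'(g)\quad\mbox{for all lifts of $g=\varphi$ and of all $g\in L[x]$ of degree $<e$.}
\end{equation}
Then $T\to F$ factors through a complete valued ring $T'$ which is $\kappa'$-approximated by $(P,\mu')$. The morphism
$T\to T'$ sends lifts of $f\in P$ at level $\beta$ to lifts of $f$ at level $\beta$.
\end{lem}
\begin{proof}
Fix a lift $\tilde\varphi$. Let $M\subset P$ consist of the polynomials of $x$-degree $<e$. Let $M_\gamma\subset T$ be
the group of elements which lift, at level $\gamma-\delta$, some $a\in M$ with $\mu'(a)\ge\gamma$. It contains
$T_{\ge\gamma-\delta+\kappa}$. Write $\gamma_i=\gamma-i\mu'(\varphi)$, and set
$$
A_\gamma=\sum_{i\ge0}M_{\gamma_i}\tilde\varphi^i,\qquad
\pi_\gamma\Bigl(\sum t_i\tilde\varphi^i\Bigr)=\sum a_i\varphi^i \bmod \{f\mid\mu'(f)\ge\gamma+\kappa'\}.
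$$
Here the sums are finite and $t_i\in M_{\gamma_i}$ lifts $a_i$. We verify the hypotheses of Lemma~\ref{lem:filt}.

\emph{The map $\pi_\gamma$ is well defined.} Suppose that $\sum t_i\tilde\varphi^i=0$, and let
$s=\sum_{i\ge1}t_i\tilde\varphi^{i-1}$. Since $t_0=-\tilde\varphi s$, the element $s$ lifts some $q\in P$ at level
$\gamma-\delta-\mu(\varphi)$, and $\mu(a_0+\varphi q)\ge\gamma-\delta+\kappa$. By orthogonality, both $a_0$ and
$\varphi q$ have $\mu$-value $\ge\gamma-\delta+\kappa$. Thus $w(s)\ge\gamma_1-\delta+\kappa$, and $t_1-s$ still lifts $a_1$
at level $\gamma_1-\delta$. Apply the same argument to the shorter relation $(t_1-s)+t_2\tilde\varphi+\cdots=0$. We obtain
$\mu(a_i)\ge\gamma_i-\delta+\kappa$ for all $i$, which suffices.

The $\pi_\gamma$ are additive and commute with the transition maps. They are surjective since $\varphi$ is orthogonal
for $\mu'$.

\emph{If $t$ lifts $f$ at level $\beta$, then $t\in A_\beta$ and $\pi_\beta(t)=f$.} Write $f=\sum a_i\varphi^i$ with
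$a_i\in M$. Then $\mu(a_i)\ge\beta-i\mu(\varphi)\ge\beta_i$. Hence $\tilde a_i\in M_{\beta_i}$, and
$t-\sum\tilde a_i\tilde\varphi^i$ lies in $T_{\ge\beta+\kappa}\subset M_\beta$. In particular, $T_{\ge\beta}\subset A_\beta$, and
the filtration is exhaustive.

\emph{The kernel of $\pi_\gamma$ is $A_{\gamma+\kappa'}$.} If $\sum t_i\tilde\varphi^i$ is in the kernel, then
$\mu'(a_i)\ge\gamma_i+\kappa'$. So $\tilde a_i\in M_{\gamma_i+\kappa'}$, while
$t_i-\tilde a_i\in T_{\ge\gamma_i-\delta+\kappa}\subset A_{\gamma_i+\kappa'}$. The converse inclusion is clear.

\emph{Products.} Let $t\in M_\beta$ and $t'\in M_\gamma$ lift $a$ and $a'$. Write $aa'=r+q\varphi$ with $r,q\in M$.
By orthogonality for $\mu'$, the element $\tilde r+\tilde q\tilde\varphi$ lies in $A_{\beta+\gamma}$, and its image is $aa'$. By
orthogonality for $\mu$, it lifts $aa'$ at level $\beta+\gamma-2\delta$, as does $tt'$. The difference of the two lies in
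$T_{\ge\beta+\gamma+\kappa'}\subset A_{\beta+\gamma+\kappa'}$.

Let $T'$ be the completion of $T$ given by Lemma~\ref{lem:filt}. Modulo $T_{\ge\gamma}$, an element of $M_\gamma$ is a sum of
terms $\tilde g\,\tilde x_2^{i_2}\cdots\tilde x_n^{i_n}$ with $g\in L[x]$, $\deg g<e$ and $\mu'(g)\ge\gamma$.
By~\eqref{eq:point} we have $v\ge\gamma$ on $A_\gamma$, so $T\to F$ factors through $T'$.
\end{proof}

Let $\bar L$ be an algebraic closure of the complete field $L$, with valuation $\val$. For $c\in\bar L$ and
$\rho\in\mathbb{R}$ let $B(c,\rho)=\{z\in\bar L\mid\val(z-c)\ge\rho\}$ be the ball of \emph{depth} $\rho$. A ball
$B=B(c,\rho)$ defines a valuation $\mu_B$ on $\bar L[x]$ by $\mu_B(x-a)=\min(\rho,\val(c-a))$. Let $n_B(g)$ be the number
of roots of $g\ne0$ in $B$, counted with multiplicity. We use the following standard facts about $g\in L[x]$.
\begin{enumerate}
\item[(B1)] If $B'\subset B$ have depths $\rho'\ge\rho$, then
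$$
n_{B'}(g)(\rho'-\rho)\le\mu_{B'}(g)-\mu_B(g)\le n_B(g)(\rho'-\rho).
$$
\item[(B2)] If $n_B(g)=0$, then $\ini(g)$ is a unit of $\gr(L[x],\mu_B)$.
\item[(B3)] A monic irreducible $\varphi\in L[x]$ with a root in $B$ is orthogonal for $\mu_B$.
\end{enumerate}
Indeed, (B1) is checked on linear factors. In (B2), $\ini(g)=\ini(g(c))$ is algebraic over the graded field $\gr L$.
For (B3), note that $n_B(g)$ is the left slope of $\rho\mapsto\mu_{B(c,\rho)}(g)$, so it depends only on $\ini(g)$. If
$\ini(r)=-\ini(q\varphi)$, then $r$ has at least as many roots as $\varphi$ in each conjugate of $B$, and so
$\deg r\ge\deg\varphi$.

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
A \emph{state} $\sigma$ consists of a ball $B$, a precision $\kappa>0$, a complete valued ring $T_\sigma$ which is
$\kappa$-approximated by $(P,\mu_B)$, and a morphism $T_\sigma\to F$. The given data form a state with $B=B(0,0)$.
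A state $\sigma'$ \emph{follows} $\sigma$ if $B'\subset B$, $\kappa'\le\kappa$, and there is a morphism
$T_\sigma\to T_{\sigma'}$ over $F$ preserving lifts at every level. In this case, if $\tilde g$ and $\tilde g'$ are lifts of
$g$ in $\sigma$ and in $\sigma'$, then
\begin{equation}\label{eq:lifts}
v(\tilde g-\tilde g')\ge\mu_B(g)+\kappa'.
\end{equation}

The \emph{excess} of a non-zero $g\in L[x]$ is $\ex_\sigma(g)=\min(\kappa,\,v(\tilde g)-\mu_B(g))$. It is independent of
the lift. It is positive exactly when $\ini(g)$ belongs to the prime ideal $\ker(\gr L[x]\to\gr F)$. By (B2), a polynomial
of positive excess has a root in $B$. The \emph{degree} of $\sigma$ is the least degree of a polynomial of positive
excess, or $\infty$ if there is none. By~\eqref{eq:lifts}, a polynomial of excess zero keeps its value and its excess in
all following states. So the degree does not decrease.

\smallskip
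\emph{Step 1: shrinking the ball without loss.} Let $\sigma$ have finite degree $e$ and depth $\rho$, and let $\varphi$ be
monic of degree $e$ with positive excess. We claim that $\sigma$ is followed by a state of the same precision and of depth
$\rho'=\rho+\ex_\sigma(\varphi)/e$.

The polynomial $\varphi$ is irreducible and has a root $c\in B$. Let $B'=B(c,\rho')$. By (B3), $\varphi$ is orthogonal for
$\mu_B$ and $\mu_{B'}$. The non-zero homogeneous elements of $\gr(L[x],\mu_B)/(\ini\varphi)$ are initial forms of polynomials
of degree $<e$. Hence this ring embeds into $\gr F$ and has dimension $\le e$ over $\gr L$, so it is a graded field. By (B1),
the kernel of $\gr(L[x],\mu_B)\to\gr(L[x],\mu_{B'})$ contains $\ini\varphi$, and therefore is generated by it. Thus
$\mu_{B'}=\mu_B$ in degrees $<e$. Again by (B1), $\mu_{B'}(\varphi)\le v(\tilde\varphi)$. Now apply Lemma~\ref{lem:aug} with
$\delta=0$.

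\smallskip
\emph{Step 2: raising the degree with small loss.} Call a chain of states $\sigma_0,\sigma_1,\ldots$, each following the
previous one, \emph{exhaustive} if its precisions are bounded below by a positive number and, for every non-zero $g\in L[x]$,
either $\ex_{\sigma_i}(g)=0$ for some $i$, or $\mu_{B_i}(g)\to\infty$. Let $\sigma$ have finite degree $e$ and precision
$\kappa$, and let $0<\varepsilon<\kappa$. We claim that either an exhaustive chain starts at $\sigma$, or $\sigma$ is followed by a
state of degree $>e$ and precision $\ge\kappa-\varepsilon$.

Assume that the second alternative fails. For a state $\tau$ of precision $\kappa$ following $\sigma$, let $\rho^*(\tau)$ be the
supremum of the depths of the states of precision $\kappa$ following $\tau$. By Step 1 it exceeds the depth of $\tau$.
Choose a chain $\sigma_0=\sigma,\sigma_1,\ldots$ of precision $\kappa$, with balls $B_i$ and depths $\rho_i$ such that
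$$
\rho_{i+1}\ge\min\bigl(i,\ \rho^*(\sigma_i)-\tfrac1{i+1}\bigr).
$$
The numbers $\rho^*(\sigma_i)$ do not increase, and they have the same limit $\rho_\infty$ as the $\rho_i$.
If $\rho_\infty=\infty$ or $\bigcap B_i=\emptyset$, then the chain is exhaustive by (B1) and (B2). We show that no other case
occurs.

Otherwise $B_\infty=\bigcap B_i$ is a ball of depth $\rho_\infty$. Let $f$ be the minimal polynomial of a point of $B_\infty$ of
least degree $e'$ over $L$. It is orthogonal for all $\mu_i=\mu_{B_i}$, $i\le\infty$. Put $\delta_i=e'(\rho_\infty-\rho_i)$, and
take $i$ so large that $2\delta_i\le\varepsilon$. For $\deg g\le e'$ we have $\mu_\infty(g)\le\mu_i(g)+\delta_i$ by (B1).
By~\eqref{eq:lifts}, a lift $\tilde g$ in $\sigma_i$ satisfies $v(\tilde g)\ge\min(\mu_j(g),\mu_i(g)+\kappa)$ for all $j\ge i$, and
hence $v(\tilde g)\ge\mu_\infty(g)$. Lemma~\ref{lem:aug} gives a state $\sigma'_i$ following $\sigma_i$, with ball $B_\infty$ and
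precision $\kappa-2\delta_i$. Its degree is at least $e'$ by (B2), and at most $e$ by assumption. So $e'\le e$. Consequently,
polynomials of degree $<e'$ have excess zero in $\sigma_i$, and $\mu_\infty=\mu_i$ on them. We can therefore apply
Lemma~\ref{lem:aug} with $\delta=0$ instead, and choose $\sigma'_i$ of precision $\kappa$. It has degree $e$.

Fix a large $i_0$ with $e(\rho_\infty-\rho_{i_0})\le\kappa/2$. Let $\varphi$ be monic of degree $e$, with excess $\eta>0$ in
$\sigma'_{i_0}$. For $i\ge i_0$, both $\sigma'_i$ and $\sigma'_{i_0}$ follow $\sigma_{i_0}$. By~\eqref{eq:lifts} and (B1), the images in
$F$ of their lifts of $\varphi$ differ by an element of value at least
$\mu_{i_0}(\varphi)+\kappa\ge\mu_\infty(\varphi)+\kappa/2$. Thus $\varphi$ has excess at least $\eta_0=\min(\eta,\kappa/2)$ in every
$\sigma'_i$. By Step 1, $\rho^*(\sigma_i)\ge\rho_\infty+\eta_0/e$ for all $i\ge i_0$. This contradicts
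$\rho^*(\sigma_i)\to\rho_\infty$.

\smallskip
\emph{Step 3: the limit.} Start with the given state, and apply Step 2 repeatedly with losses of sum at most $\kappa/2$. Either
we meet an exhaustive chain, or we reach a state of degree $\infty$ (and repeat it), or the degrees tend to infinity. In each
case we obtain an exhaustive chain $(\sigma_i)$ starting at $T$.

Let $\q\subset L[x]$ be the prime ideal of those $g$ for which $\mu_{B_i}(g)\to\infty$. For any element of $P$ outside $\q P$, the
values are eventually constant. They define a valuation on $\bar P=(L[x]/\q)[x_2,\ldots,x_n]$. For $\kappa_0>0$ below all the
precisions, $\bar P^{[\kappa_0]}$ is the direct limit of the rings $(P,\mu_{B_i})^{[\kappa_0]}$. Apply Lemma~\ref{lem:filt} to
$\varinjlim T_{\sigma_i}$, filtered by the groups $\varinjlim(T_{\sigma_i})_{\ge\gamma}$. We get a complete valued ring $T_\infty$
approximated by $\bar P$, and morphisms $T\to T_\infty\to F$. The second one preserves the values of lifts of elements of
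$\Sigma'=(L[x]/\q)\setminus\{0\}$, because the chain is exhaustive. So it extends to $T'=(T_\infty)_{\Sigma'}$. This is a twisted
polydisc of dimension $n-1$, approximated by $\Frac(L[x]/\q)[x_2,\ldots,x_n]$.

Finally, let $\Sigma=L[x_2,\ldots,x_n]\setminus\{0\}$ and $D=T_\Sigma$. This is a twisted disc, approximated by
$L(x_2,\ldots,x_n)[x]$. Elements of $\Sigma$ have the same value in all states, so $T\to T'$ preserves the values of their lifts.
Hence $T\to\widehat{\Frac(T')}$ extends to $D$.
\end{proof}

\section{The case of valuation rings}

A family $E_\bullet$ of classes $E_x\in H^1(k(x),G)$, indexed by the points of a scheme $X$, is called \emph{valuative} if
the following holds: for every valuation ring $V$ and every $f\colon\Spec(V)\to X$, there is a torsor over $V$ whose fibre at
each point $y$ is $E_{f(y)}\otimes k(y)$. The fibres of a torsor over $X$ form such a family. Valuative families can be pulled
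back along arbitrary morphisms.

\begin{thm}\label{thm:val}
Let $X$, $G$ and $E$ be as in Theorem~\ref{thm:main}. Then $E$ is the generic member of a unique valuative family on $X$.
\end{thm}
\begin{proof}
A regular system of parameters at a point $x$ joins the generic point to $x$ by a chain of specializations. Each of them is
given by a discrete valuation ring whose two fields are the residue fields of the two points. So uniqueness follows from
Theorem~\ref{thm:known}(a).

For existence we can thus assume that $X=\Spec(R)$, where $(R,\m,k)$ is local. We use induction on $d=\dim R$. The case
$d\le2$ is Theorem~\ref{thm:known}(b). Let $d\ge3$. By induction and uniqueness, we have a valuative family $E_\bullet$ on
$U=X\setminus\{\m\}$. Let $x_1,\ldots,x_d$ be a regular system of parameters. The class $E_{(x_1)}$ is unramified on $R/x_1$,
since the points of codimension one of $\Spec(R/x_1)$ lie in $U$. By induction it belongs to a valuative family on $\Spec(R/x_1)$,
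which agrees with $E_\bullet$ on $U$. This defines $E_\m$.

Let $F$ be a valued field with a local homomorphism $R\to F^\circ$ whose kernel $\q$ is different from $\m$. Call $F$
\emph{good} if $E_\q\otimes F$ extends to a torsor over $F^\circ$ with closed fibre induced by $E_\m$. Goodness passes to valued
extensions of $F$. By Lemma~\ref{lem:glue}(c) it descends from $\widehat F$ to $F$.

It is enough to prove that all such $F$ are good. Indeed, let $R\to V$ be a local homomorphism to a valuation ring, with
kernel $\q$. We can replace $V$ by $V\cap k(\q)$, which has finite rank since it dominates a Noetherian local domain with the same
fraction field. Lemma~\ref{lem:glue}(b) then reduces us to the subquotients of $V$ of rank one. Those whose spectrum maps into $U$
or onto $\{\m\}$ present no problem.

\smallskip
\emph{Step 1: the field $K$ with the $\m$-adic order valuation $\ord$ is good.} Let $R'$ be the localization of $R[x_1/x_2]$ at
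the prime generated by $\m$. It is a regular local ring with parameters $x_2,\ldots,x_d$, and its punctured spectrum maps into
$U$. So $E$ is unramified on $R'$. By induction it belongs to a valuative family $E'_\bullet$ on $\Spec(R')$, which is the pullback
of $E_\bullet$ away from the closed point. The ring $R'/x_2$ is a regular $R/x_1$-algebra of dimension $d-2\ge1$. On its spectrum,
$E'_\bullet$ and the pullback of the family on $\Spec(R/x_1)$ have the same generic member, hence coincide. So the member of
$E'_\bullet$ at the closed point is induced by $E_\m$. Since the valuation ring of $\ord$ dominates $R'$, the claim follows.

\smallskip
\emph{Step 2: propagation.} Let $T$ be a twisted polydisc with a homomorphism $R\to T^\circ$ such that $\m$ maps into $T_{>0}$ and
$\m T=T$. Assume that $\Frac(T)$ is good. We claim that, for every morphism $T\to F$ to a complete valued field, $F$ is good.

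If $T$ has dimension $0$, then $F$ is a valued extension of the field $T$, and there is nothing to prove.

Let $T$ be a twisted disc and $F_0=\Frac(T)$. Then $T$ is a principal ideal domain and $\Spec(T)$ maps into $U$. By
Lemma~\ref{lem:glue}(a) and Theorem~\ref{thm:known}(a), there is a torsor over $T$ all of whose fibres are induced by $E_\bullet$.
Represent it by $\xi\in Y(T)$. Since $F_0$ is good, there is $g\in GL_N(F_0)$ such that $g\xi\in Y(F_0^\circ)$ has closed fibre
induced by $E_\m$. By Lemma~\ref{lem:hartogs} we can take $g\in GL_N(T)$. Then
$$
g\xi\in Y(T)\cap Y(F_0^\circ)=Y(T^\circ).
$$
Consider the restriction of the corresponding torsor to the $k$-algebra $T^\circ/T_{>0}=l[x]$. Its generic fibre is induced by
$E_\m$. By Theorem~\ref{thm:known}(a), so are all its fibres. The pullback of $g\xi$ along $T^\circ\to F^\circ$ now shows that $F$ is good.

Let $T$ have dimension $n\ge2$, and take $T'$ and $D$ from Theorem~\ref{thm:disc}. The field $\Frac(D)$ is good, being a valued
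extension of $\Frac(T)$. By the case of a disc, $\widehat{\Frac(T')}$ is good, hence so is $\Frac(T')$. We conclude by induction on $n$.

\smallskip
\emph{Step 3: conclusion.} Let $(F,v)$ be as above. We can assume that it is complete. Let $y$ be one of the $x_i$ of least value, and
normalize $v$ so that $v(y)=1$. The ring $S=R[\m/y]$ maps to $F^\circ$, and $S/y\cong k[t_1,\ldots,t_{d-1}]$. On $S[1/y]=R[1/y]$ the
valuation $\ord$ is the one given by the filtration $(y^jS)_{j\in\mathbb{Z}}$. Let $T$ be the completion of this valued ring. Its values
are integers, and $\gr T=k[y^{\pm1}][t_1,\ldots,t_{d-1}]$. Hence $T$ is $1$-approximated by $k(y)[t_1,\ldots,t_{d-1}]$, where $k(y)$
has the $y$-adic valuation. So $T$ is a twisted polydisc, and $R\to F$ extends to a morphism $T\to F$. By Step 1, $\Frac(T)$ is good.
By Step 2, so is $F$.
\end{proof}

\begin{cor}
The set of unramified classes in $H^1(k(X),G)$ is contravariant for arbitrary morphisms of regular integral Noetherian
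schemes, compatibly with the pullback of torsors.
\end{cor}
\begin{proof}
By Theorem~\ref{thm:val}, it is the set of valuative families on $X$.
\end{proof}

\section{The centre of the blow-up}

\begin{thm}\label{thm:unr}
Conjecture~\ref{conj} holds for unramified regular local rings.
\end{thm}

In this section $O$ is a prime field or $\mathbb{Z}_{(p)}$, with maximal ideal $\m_O$. We call a local ring \emph{standard} if it is
the henselization, along a proper ideal, of a local ring of a smooth $O$-scheme. The zero ideal is allowed. A standard ring is
regular, and is ind-\'etale over some $O[x_1,\ldots,x_n]$. We denote by $R\{t\}$ the henselization of $R[t]$ along $t$, and by
$A[u]_{1+u}$ the localization of $A[u]$ at $1+uA[u]$.

\begin{lem}\label{lem:curve}
Let $(R,\m,k)$ be standard and $g\in R\setminus\m_OR$. There is a homomorphism $\pi\colon R\to R\{t\}$, equal to the identity modulo
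$t$, such that $\pi(g)$ has non-zero image in $k[[t]]$. For every reductive $R$-group $H$ there is an isomorphism
$\pi^*H\cong H_{R\{t\}}$ which is the identity modulo $t$.
\end{lem}
\begin{proof}
The substitution $x_i\mapsto x_i+t^{e_i}$ extends uniquely to such a $\pi$, as $R$ is ind-\'etale over $O[x_1,\ldots,x_n]$. Similarly,
$x_i\mapsto x_i+t_i$ defines a map $R/\m_OR\to k[[t_1,\ldots,t_n]]$. Its kernel is a prime lying over the zero ideal of
$(O/\m_O)[x_1,\ldots,x_n]$, so it is zero. Choose weights $e_i\ge1$ for which the image of $g$ has only one monomial of least weight.
The scheme $\Isom(\pi^*H,H)$ is a disjoint union of smooth affine schemes~\cite[Exp. XXIV]{SGA3}, so its section modulo $t$
lifts~\cite[Theorem 2.1.6]{BC}.
\end{proof}

\begin{lem}\label{lem:hens}
Let $R$ be a local ring of a smooth $O$-scheme, and let $E$ be unramified on $R$. Then $E\otimes\Frac(R^h)$ extends to the
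henselization $R^h$ of $R$ at its maximal ideal $\m$.
\end{lem}
\begin{proof}
Extend $E$ to an open $U\subset\Spec(R)$ whose complement $C$ has codimension $\ge2$. Choose $g\notin\m_OR$ vanishing on $C$, and let
$\pi\colon R\to A_1=\widehat R[[t]]$ be given by Lemma~\ref{lem:curve}. Identify $\pi^*G$ with $G_{A_1}$. The preimage $C_1$ of $C$ in
$\Spec(A_1)$ is finite over $\widehat R$ by Weierstrass preparation. Its section by $t=0$ has dimension $\le\dim R-2$. So $C_1$ has
codimension $\ge2$ and does not dominate $\Spec(\widehat R)$.

Let $A_2$ and $A_{12}$ be the $\m$-adic completions of $\widehat R[t^{-1}]$ and $A_1[t^{-1}]$. The ring $A_{12}$ is complete local with
residue field $k((t))$, and its spectrum maps into $U$. Let $E_0$ be the torsor over $R^h$ lifting the class $E_\m$ of
Theorem~\ref{thm:val}. That theorem, applied to $R\to k[[t]]$, shows that $\pi^*E\cong E_0$ over $k((t))$, and hence over $A_{12}$.

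By formal patching~\cite{Ha}, coherent sheaves on $\mathbb{P}^1_{\widehat R}$ correspond to pairs of finite modules over $A_1$ and $A_2$
identified over $A_{12}$. (One glues modulo every $\m^j$ and applies Grothendieck's existence theorem.) The coordinate ring of $G$ is
a union of finitely generated subcomodules. The coherent sheaves associated with them by $\pi^*E$ are torsion-free, so their direct
images from $\Spec(A_1)\setminus C_1$ to $\Spec(A_1)$ are coherent. We patch these with the modules associated by $E_0$ over $A_2$, and take
the union. This gives a $G$-scheme affine over $\mathbb{P}^1_{\widehat R}$. By flat descent it is a torsor outside $C_1$. Over
$\Frac(\widehat R)$ we get a torsor on the projective line with fibres $E$ at $0$ and $E_0$ at $\infty$. These are isomorphic by
Theorem~\ref{thm:known}(c). By Artin approximation they are isomorphic over $\Frac(R^h)$.
\end{proof}

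The next lemma is a variant of Quillen's dilation argument~\cite{Q}; compare also~\cite{Liu}.

\begin{lem}\label{lem:const}
Let $H$ be a reductive group over a Noetherian ring $A$. Let $Q$ be a Zariski-locally trivial $H$-torsor over a principal open
$V=\Spec(\Gamma)$ of $\mathbb{A}^1_A$. Let $S$ be an $A$-algebra with Jacobson radical $J$, and let $a,a'\in V(S)$ be congruent
modulo $J$. Then $a^*Q\cong a'^*Q$.
\end{lem}
\begin{proof}
For an ideal $I\subset\Gamma$ let $I(a)\subset S$ be its extension along $a$. Call $I$ \emph{fine} if the claim holds for all $S,a,a'$
with $a'-a\in I(a)J$. We have to show that the unit ideal is fine.

Let $Q$ be trivial over $\Gamma_f$, and let $\tau$ be the coordinate of $V$. The affine scheme $\Isom(\tau^*Q,(\tau+u)^*Q)$ over
$\Gamma[u]_{1+u}$ has a section over $\Gamma_f[u]_{1+u}$ which is the identity at $u=0$. So it has a point over
$$
\Gamma\times_{\Gamma_f}\Gamma_f[u]_{1+u}=\varinjlim_j\Gamma[u_j]_{1+u_j},\qquad u=f^ju_j,
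$$
and hence over some $\Gamma[u_j]_{1+u_j}$. This means that $(f^j)$ is fine.

Let $I_1$ and $I_2$ be fine, $I=I_1+I_2$, and $a'-a\in I(a)J$. By Nakayama's lemma $I(a)=I_1(a)+I_2(a')$. Write $a'-a=u_1+u_2$ with
$u_1\in I_1(a)J$ and $u_2\in I_2(a')J$. Both $a^*Q$ and $a'^*Q$ are isomorphic to the fibre of $Q$ at $a+u_1=a'-u_2$. So $I$ is fine.
\end{proof}

\begin{lem}\label{lem:eff}
Let $R$ be standard of dimension $\ge2$, and let $H$ be a reductive $R$-group. Let $\Delta$ be a generically trivial $H$-torsor over
an open $U\subset\Spec(R)$ containing all points of codimension one, and let $0\ne\theta\in R$ vanish on the complement of $U$. Then
$\Delta$ becomes trivial over $R_\theta[u][1/hz]$ for some $h\in R_\theta[u]$ with $h(0)=1$ and some monic $z\in R[u]$.
\end{lem}
\begin{proof}
By Theorem~\ref{thm:known}(a), $\Delta$ is trivial at the prime $\m_OR$. So it is defined and trivial over $R_g$ for some
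$g\in\m\setminus\m_OR$. Apply Lemma~\ref{lem:curve} and pass to a finite stage. We get a local essentially \'etale $R[t]$-algebra $A$ with
$A/t=R$, and an $H$-torsor $\pi^*\Delta$ on an open of $\Spec(A)$. It restricts to $\Delta$ at $t=0$, and is trivial outside
$C=\Spec(A/t\pi(g))$. The closed fibre of $C$ over $R$ is $\Spec(k[t]/t^j)$ with $j\ge2$.

We embed $C$ into the affine line, as in the lemmas of Lindel and Gabber. By Zariski's main theorem, $A/t\pi(g)$ is the localization
of a finite $R$-algebra $B$ at a maximal ideal $\n$. Choose $\psi_0\in B$ which reduces to $t$ in the factor $k[t]/t^j$ of $B/\m B$ and
to $1$ in the other factors. Subtracting an element of $\m$, we can assume that $\psi_0$ vanishes on the section $t=0$. Lift its image
to $\psi\in tA$. Then $\psi\equiv t\bmod(\m,t^2)$, so $u\mapsto\psi$ defines an essentially \'etale local homomorphism
$R[u]_{1+u}\to A$. The ideal $\n$ is the only prime of $B$ over $(\m,u)$. Therefore $C$ is finite over $R[u]_{1+u}$, and by Nakayama's
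lemma it maps isomorphically onto a closed subscheme $C_0$. The preimage of $C_0$ in $\Spec(A)$ is local and contains $C$ as an open and
closed subscheme, so it equals $C$. Finally, $C_0$ is contained in $\{z=0\}$, where $z$ is a monic polynomial with $z(\psi_0)=0$.

Patch $\pi^*\Delta$ with the trivial torsor on the complement of $C_0$, and spread out. We obtain an $H$-torsor $Q$ over an open
neighbourhood of $U\times\{0\}$ in $\mathbb{A}^1_R$. It restricts to $\Delta$ at $u=0$, and is trivial where $z\ne0$. By
Theorem~\ref{thm:known}(a) it is Zariski-locally trivial. Restrict $Q$ to a principal open of $\mathbb{A}^1_{R_\theta}$ containing the
zero section. Lemma~\ref{lem:const}, applied to the points $0$ and $u$, shows that $Q\cong\Delta$ over $R_\theta[u]_{1+u}$. The claim follows.
\end{proof}

\begin{lem}\label{lem:move}
Let $G$ be a reductive group over a regular local ring $S$. Let $\theta\ne0$ be a non-unit of $S$, and let $R$ be the henselization
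of $S$ along $\theta$. Let $E$ be a torsor over $S_\theta$ and $E_1$ a torsor over $R$. Suppose that they become isomorphic over
$R_\theta[u][1/hz]$, where $h(0)=1$ and $z\in R[u]$ is monic. Then the generic fibre of $E$ extends to $S$.
\end{lem}
\begin{proof}
All the data are defined over a local essentially \'etale $S$-algebra $S_1$ with $S_1/\theta=S/\theta$. Write $S_1=B_\n$, where $B$ is the
integral closure of $S$ in $\Frac(S_1)$. Then $B$ is finite over $S$, and $S_1/\theta$ is a direct factor of $B/\theta$. Let $b\in B$ lift the
corresponding idempotent. So $b\notin\n$, and $b\in\theta B_{\n'}$ for all other maximal ideals $\n'$ of $B$. Choose $s\in B\setminus\n$ and
$j\ge 0$ such that $(\theta s)^jh\in B[u]$, and specialize at
$$
u=a=(sb)^{j+2}/\theta .
$$
Since $sb$ is a unit of $S_1$, the element $z(a)$ is a unit of $S_1[1/\theta]$. The element $h(a)$ lies in $B_\theta$, and also in
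$1+\theta B_{\n'}$ for every $\n'\ne\n$. Choose $r$ such that $f=\theta^rh(a)\in\theta B$. Then $E\cong E_1$ over $S_1[1/f]$.

A prime of $B$ which contains $f$ and lies in some $\n'\neq\n$ contains $\theta$, so it does not lie in $\n$. Hence $S_1/f$ is a direct
factor of $B/f$, and is finite over $S$. By Nakayama's lemma $S\to S_1/f$ is surjective. Let $I\subset\theta S$ be its kernel. As in the
previous proof, $IS_1=fS_1$. We can therefore patch $E_1$ over $S_1$ with $E$ over $\Spec(S)\setminus V(I)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unr}]
Let $E$ be unramified on an unramified ring $R$ of dimension $\ge2$. Extend it to an open with complement of codimension $\ge2$. By
Popescu's theorem~\cite{Po}, $R$ is a direct limit of local rings of smooth $O$-schemes along local maps. The group, the open set and the
torsor descend to one of these rings. There the complement contains no divisor, since the equation of such a divisor would cut out a
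subset of codimension $\le1$ in $\Spec(R)$. So we can assume that $R$ is a local ring of a smooth $O$-scheme, and use induction on $\dim R$.

For a non-empty closed $W\subset\Spec(R)$, let $R_W$ be the henselization of $R$ along $W$. We show by Noetherian induction on $W$ that
$E\otimes\Frac(R_W)$ extends to $R_W$. For $W=\Spec(R)$ this is the theorem. For $W=\{\m\}$ it is Lemma~\ref{lem:hens}.

Otherwise, choose a non-closed point $w\in W$. The torsor $E$ extends to the local ring of $w$, which has smaller dimension. By
Lemma~\ref{lem:glue}(a) it extends to an open $U$ containing $w$ and all points of codimension one. Choose $\theta\in\m$ vanishing on the
complement of $U$ but not at $w$, and set $W'=W\cap V(\theta)\ne W$. By the inductive assumption there is an extension $E_1$ over $R_{W'}$.
The $\Aut(E_1)$-torsor $\Isom(E_1,E)$ over the preimage of $U$ is generically trivial, so Lemma~\ref{lem:eff} applies to it. Since $R_{W'}$
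is the henselization of $R_W$ along $\theta$, Lemma~\ref{lem:move} gives an extension over $R_W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
Let $U\subset X$ be the set of points to whose local rings $E$ extends. It is open and dense. Its complement $Z$ satisfies (1) by
Theorems~\ref{thm:unr} and~\ref{thm:known}(b).

Let $\mathfrak{X}$ be the inverse limit of the blow-ups of $X$ with centres supported on $Z$. It is quasi-compact and surjects onto each
of them. Every local ring $S'$ of $\mathfrak{X}$ is the preimage in $\mathcal{O}_{X,x}$ of a valuation ring $V$ of $k(x)$, for some $x\in U$;
see~\cite[\S 2.2]{Te-RZ}. Let $E_\bullet$ be the valuative family of Theorem~\ref{thm:val}. By uniqueness, an extension of $E$ to
$\mathcal{O}_{X,x}$ has closed fibre $E_x$. The class $E_x$ extends to $V$. So $E$ extends to $S'$ by Lemma~\ref{lem:glue}(b).

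Each of these extensions is defined over an open subset of one of the blow-ups. The preimages of finitely many such open subsets cover
$\mathfrak{X}$. Any blow-up $X'$ in the system which dominates the finitely many blow-ups involved satisfies (2). The two claims of
Corollary~\ref{cor:main} are contained in Theorems~\ref{thm:val} and~\ref{thm:unr}.
\end{proof}

\end{document}
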